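\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{{\mathbb E}}
\newcommand{\norm}[1]{{\mathopen\|#1\mathclose\|}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Singular values of matrices with independent entries]
{Singular Values and Unitarily Invariant Norms of Random Matrices
with Independent Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Random matrix, independent entries, singular values,
symmetric sequence space, rearrangement invariant space}
\subjclass{60B20, 60G50, 46B45, 47B10}

\begin{abstract}
\noindent
Let $X$ be a random matrix whose entries are independent and
symmetrically distributed, but otherwise arbitrary.  We show that
approximating $X$ by a matrix of rank $k$ is, up to universal constants,
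no more effective than deleting $k$ of its rows and columns.  This is a
quantitative form of the theorem of Frobenius and K\"onig.  We also give
an approximate formula for the whole sequence of singular values, and
hence for every unitarily invariant norm of $X$.  This extends a theorem
of Montgomery-Smith, which is the diagonal case, and a theorem of
Lata{\l}a, van Handel and Youssef on Schatten norms of Gaussian matrices.
\end{abstract}

\maketitle

\section{Introduction}

Following work of Gordon, Litvak, Sch\"utt and Werner \cite{glsw},
Montgomery-Smith \cite{ms} found an approximate formula for
$\norm{\norm{(X_i)}_N}_M$, where the $X_i$ are independent, $N$ is a
symmetric sequence space, and $M$ is a rearrangement invariant space.
Behind the formula lies the fact that the $k$th largest of the $|X_i|$
can be located, provided one is willing to change $k$ by a constant
factor.  Now a sequence is a diagonal matrix, and its order statistics
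are singular values.  So it is natural to pose the same problem for a
full matrix $X=(X_{ij})$ with independent entries.  How large are its
singular values $s_1(X)\ge s_2(X)\ge\cdots$, and how large is the
unitarily invariant norm
\[
   \norm X_{S_N}=\norm{(s_k(X))}_N\,?
\]

Matrices will be real, rectangular, and (until the last remark) finite,
and $\norm A$ is the operator norm.  The spaces $M$ and $N$ are Banach
spaces with $\norm 1_M=\norm{e_1}_N=1$.  The letters $C$, $C_1,\dots$
stand for universal positive integers, and $A\approx B$ means that $A/B$
lies between two positive constants, which are universal unless we say
otherwise.

The answer is best described by means of an idea from combinatorics.
Call a row or a column a {\bf line}.  If $I$ is a set of lines, let $A^I$
be the matrix $A$ with those lines replaced by zeros.  Compare
\[
   s_k(A)=\min_{\rank B<k}\norm{A-B}
   \qquad\text{with}\qquad
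   d_k(A)=\min_{|I|<k}\norm{A^I}.
\]
Clearly $s_k(A)\le d_k(A)$.  The theorem of Frobenius and K\"onig (see
\cite{edmonds}) says that if the non-zero entries of $A$ are generic,
then the rank of $A$ is the least number of lines that cover them.  In
other words, $s_k(A)=0$ implies $d_k(A)=0$.  We will prove that if the
entries of $X$ are independent and symmetrically distributed, then with
high probability
\begin{equation}
\label{e konig}
   d_{Ck}(X)\le C\,s_k(X).
\end{equation}

Moreover both sides can be computed from the moduli of the entries.  Let
$\sigma(A)$ be the largest Euclidean norm of a line of $A$, and put
\begin{align*}
   R_p(A)&=\max\Bigl\{\norm{(c_{ij}A_{ij})}\colon |c_{ij}|\le1,\
           \sum c_{ij}^2\le p\Bigr\},\\
   Y_k(A)&=\max_{p=0,1,2,\dots}\ \min_{|I|<2^pk}\
           \bigl(\sigma(A^I)+R_p(A^I)\bigr).
\end{align*}
All three quantities are non-decreasing functions of the $|A_{ij}|$.  For
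a diagonal matrix whose $k$th largest modulus is $x_k^*$, we have
$x_k^*\le Y_k\le2x_k^*$.  For a direct sum of $L$ blocks of signs, each of
size $n\times n$, we have
$Y_k\approx\sqrt n+\min\{n,\sqrt{\log(L/k)}\}$ when $k\le L$.  In the
second example all lines look alike until the signs are seen, so that the
lines deleted in (\ref{e konig}) have to depend on the signs.

Earlier work has dealt with particular norms.  Seginer \cite{seginer}
found $\E\norm X$ for identically distributed entries.  Lata{\l}a, van
Handel and Youssef \cite{lvhy}, building on \cite{bvh}, found
$\E\norm X_{S_N}$ for Gaussian entries of arbitrary variances when
$N=\ell_p$, $2\le p\le\infty$.  (See \cite{pt} for operator norms of
Gaussian matrices from $\ell_p$ to $\ell_q$.)  Noncommutative Khintchine
inequalities cover many other spaces $N$, see \cite{cadilhac},
\cite{lpx}, but their constants degenerate as $N$ approaches
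$\ell_\infty$.  For weighted random signs, $Y_1$ is equivalent to the
expression that Lata{\l}a and \'Swi\k{a}tkowski \cite{ls} conjectured for
$\E\norm X$.  They proved the lower bound, and Lata{\l}a \cite{latala}
proved the upper bound within a triple logarithm of the dimension.  Our
$Y_k$ is modelled on their expression.  This endpoint is included in what
follows, but our subject is the rest of the spectrum; for $k=1$,
inequality~(\ref{e konig}) is trivial.

Deleting lines in order to reduce the norm is known as regularization.
It was studied for sparse random graphs in \cite{feige-ofek} and
\cite{llv}, and for identically distributed entries in \cite{rv} and
\cite{jss}.  Those papers bring the norm down to a level dictated by the
variances.  Inequality~(\ref{e konig}) says that at every level, and
without any assumption on moments or homogeneity, deletion does
essentially as well as the best perturbation of small rank.

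Here is our main result.

\begin{thm}
\label{t main}
There is a universal constant $C$ with the following property.  Let $X$
have independent, symmetrically distributed entries, and let $k\ge1$ be
an integer.  Then, conditionally on the moduli $|X_{ij}|$, each of the
inequalities
\[
   Y_{Ck}(X)\le C\,s_k(X),\qquad d_{Ck}(X)\le C\,Y_k(X)
\]
holds with probability at least $1-e^{-k}$.  In particular
(\ref{e konig}) holds, with $C^2$ in place of $C$, with probability at
least $1-2e^{-k}$.
\end{thm}

The change of index cannot be avoided: an $n\times n$ matrix of random
signs has $s_n$ of order $n^{-1/2}$, while $d_n\ge1$.  From
Theorem~\ref{t main} we obtain the matrix form of the theorem of
\cite{ms}.

\begin{thm}
\label{t norm}
Let $X$ have independent entries of mean zero, and let $y_k$ be the
smallest median of $Y_k(X)$.  Suppose that $L_q\subset M$ continuously for
some $1\le q<\infty$.  Then for every symmetric sequence space $N$,
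\[
   \norm{\norm X_{S_N}}_M\approx
   \norm{\max_{i,j}|X_{ij}|}_M+\norm{(y_k)}_N ,
\]
with constants that depend only on $q$ and the norm of the inclusion.
\end{thm}

If the moduli are constant, this is an explicit formula.  In general it
leaves one to find the median of an explicit monotone function of
independent variables.  In the last section we do this for Gaussian
entries.

\section{Proof of Main Theorem}

Write $\nu(A,\lambda)$ for the number of singular values of $A$ that
exceed $\lambda$, and put
$\sigma_k(A)=\min_{|I|<k}\sigma(A^I)$, so that $\sigma_k\le Y_k$.  We use
freely the inequalities
\begin{gather*}
   \nu(A+B,\lambda+\mu)\le\nu(A,\lambda)+\nu(B,\mu),\\
   s_{k+l}(A+B)\le s_k(A)+s_l(B),\qquad
   Y_{k+l}(A+B)\le Y_k(A)+Y_l(B),
\end{gather*}
as well as $R_p\le\sqrt p\,\sigma$, and $R_p\le\sqrt{p/q}\,R_q$ for
$p\ge q\ge1$.  For a finite sequence $x$ and $t>0$, let
\begin{align*}
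   K(x,t)&=\inf\{\norm{x'}_1+t\norm{x''}_2\colon x=x'+x''\}\\
   &=\max\{\langle c,x\rangle\colon\norm c_\infty\le1,\ \norm c_2\le t\}.
\end{align*}
The \emph{dilation} of $A$ is the symmetric matrix
$\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$.  It is
indexed by the lines of $A$, and its positive eigenvalues are the non-zero
singular values of $A$.  For a symmetric matrix $H$, put
\[
   \Gamma_k(H)=\max\{\tr H\rho\colon\rho\succeq0,\ \rho_{ii}\le1,\
   \tr\rho\le k\}.
\]

The first lemma is the heart of the paper.  It says that, on average, one
deletion for each large eigenvalue is enough.  Diagonal multipliers were
used to select the deleted lines in \cite{llv}, in the form of the
Grothendieck--Pietsch factorization.  The logarithmic term below is in
the spirit of the barriers of \cite{bss}, viewed as regularizers as in
\cite{alo}.

\begin{lemma}
\label{l delete}
Let $H$ be a symmetric random matrix whose entries on and above the
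diagonal are independent with mean zero, and suppose that
$\sigma(H)\le\sigma$ almost surely, where $\sigma>0$.  Let $\lambda>0$,
let $\eta=16\sigma^2/\lambda$, and let $\nu$ be the number of eigenvalues
of $H$ that exceed $\lambda$.  Then there is a random set $I$ of indices
with $\E|I|\le\E\nu$ such that the principal submatrix of $H$ on the
complement of $I$ has no eigenvalue above $\lambda+\eta$.  Moreover
\[
   \E\Gamma_k(H)\le k(\lambda+\eta)+\tfrac12\lambda\,\E\nu .
\]
\end{lemma}

\begin{proof}
Let $\rho$ be the maximizer of the strictly concave function
\[
   \tr H\rho-(\lambda+\eta)\tr\rho+\eta\log\det(1+\rho)
\]
on the compact convex set $\{\rho\succeq0,\ \rho_{ii}\le1\}$.  It depends
continuously on $H$.  Put $I=\{i\colon\rho_{ii}=1\}$, so that
$|I|\le\tr\rho$.  The constraints are strictly feasible, and so there are
Lagrange multipliers: a diagonal $D\succeq0$ that vanishes off $I$, and
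$S\succeq0$ with $S\rho=0$, such that
\[
   H=\lambda+\eta\rho(1+\rho)^{-1}+D-S .
\]
We draw three conclusions.  First, $H\preceq\lambda+\eta+D$.  This gives
the assertion about the principal submatrix, and also
$\Gamma_k(H)\le k(\lambda+\eta)+\tr D$.  Second,
$\langle Hx,x\rangle>\lambda|x|^2$ for non-zero $x$ in the range of
$\rho$, and hence $\rank\rho\le\nu$.  Third,
$0\le\tr D\le\tr H\rho-\lambda\tr\rho$.  Therefore the lemma will follow
once we show that
\begin{equation}
\label{e parts}
   \E\tr H\rho\le\tfrac12\lambda\,\E(\rank\rho+\tr\rho).
\end{equation}

Let $P$ be the orthogonal projection onto the range of $\rho$, and put
$G=1+\rho$ and $a_i=(P+\rho)_{ii}$.  Fix $i$ and $j$, and form $H'$ by
replacing $H_{ij}=H_{ji}$ with an independent copy.  Primes will denote
the objects built from $H'$.  Put
\[
   \delta=H_{ij}-H'_{ij},\qquad\Delta=\rho-\rho',\qquad
   W=G^{-1/2}\Delta\,G'^{-1/2}.
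\]
Add the first order conditions for the optimality of $\rho$ against
$\rho'$, and of $\rho'$ against $\rho$.  This gives
\[
   2|\delta\Delta_{ij}|\ge\tr(H-H')\Delta
   \ge\eta\tr(G'^{-1}-G^{-1})\Delta=\eta\norm W_\HS^2 .
\]
Next, $(1-P)\Delta(1-P')=0$.  Since $P$ commutes with $G$, and $P'$ with
$G'$, we also have $(1-P)W(1-P')=0$.  So with $x=G^{1/2}e_i$ and
$x'=G'^{1/2}e_j$,
\[
   \Delta_{ij}=\langle x,Wx'\rangle
   =\langle Px,PWx'\rangle+\langle x,(1-P)WP'x'\rangle .
\]
Here $|x|^2\le2$, $|x'|^2\le2$, $|Px|^2=a_i$ and $|P'x'|^2=a'_j$.  By the
Cauchy--Schwarz inequality,
$\Delta_{ij}^2\le2(a_i+a_j')\norm W_\HS^2$.  Combining the two estimates,
\[
   |\Delta_{ij}|\le\frac4\eta\,|\delta|\,(a_i+a'_j).
\]
The pair $(H,H')$ is exchangeable, and $H'_{ij}$ has mean zero and is
independent of $H$.  Hence
\begin{align*}
   \E H_{ij}\rho_{ij}=\tfrac12\E\,\delta\Delta_{ij}
   &\le\frac2\eta\,\E\,\delta^2(a_i+a_j)\\
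   &=\frac2\eta\,\E\,(H_{ij}^2+\E H_{ij}^2)(a_i+a_j).
\end{align*}
Summing over $i$ and $j$ gives
$\E\tr H\rho\le8\sigma^2\eta^{-1}\,\E\sum_ia_i$, which is (\ref{e parts}).
\end{proof}

For the rest of this section we condition on the moduli.  Thus
$X=(b_{ij}\eps_{ij})$, where $b$ is a fixed matrix and the $\eps_{ij}$ are
independent random signs.  To apply Lemma~\ref{l delete} we have to count
the large singular values, and we begin with a bound for moments.

\begin{lemma}
\label{l moment}
Let $H$ be the dilation of $X$, and let $n$ be the number of non-zero
lines of $b$.  Then for every integer $p\ge1$,
\[
   \E\tr H^{2p}\le n\,\bigl(3\sigma(b)+3R_p(b)\bigr)^{2p}.
\]
\end{lemma}

\begin{proof}
For a set $F$ of positions $(i,j)$, let $w_F=\prod_F\eps_{ij}$ be the
corresponding Walsh function.  Let $A_{ij}$ be the creation operator on
$L_2$, which sends $w_F$ to $\eps_{ij}w_F$ if $(i,j)\notin F$, and to $0$
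otherwise.  Multiplication by $\eps_{ij}$ is $A_{ij}+A_{ij}^*$.  Put
$\kappa^2=\sigma(b)^2+2R_p(b)^2$.  We claim that if the functions $\psi_j$
have Walsh degree at most $p$, then
\begin{equation}
\label{e create}
   \sum_i\Bigl\|\sum_jb_{ij}A_{ij}\psi_j\Bigr\|_2^2
   \le\kappa^2\sum_j\norm{\psi_j}_2^2 .
\end{equation}

The \emph{type} of $w_F$ is the sequence $(r_i)$, where $r_i$ is the
number of elements of $F$ in row $i$.  For fixed $i$, all the operators
$A_{ij}$ change the type in the same way.  So both sides of
(\ref{e create}) split as sums over types, and we may assume that all the
$\psi_j$ are of a single type, with $\sum r_i\le p$.  Write
$\psi_j=u_j\phi_j$, where $u_j=\norm{\psi_j}_2$ and $\norm{\phi_j}_2\le1$.
For any scalars $z_j$,
\[
   \Bigl\|\sum_jz_jA_{ij}\phi_j\Bigr\|_2
   \le\min\bigl\{\norm z_1,\ \sqrt{r_i+1}\,\norm z_2\bigr\}.
\]
The first bound is the triangle inequality.  The second is the
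Cauchy--Schwarz inequality, since at most $r_i+1$ values of $j$ contribute
to any one Walsh coefficient.  It follows that the left side is at most
$K(z,\sqrt{r_i+1})$.

Take $z_j=b_{ij}u_j$.  The rows with $r_i=0$ contribute at most
$\sum_{i,j}b_{ij}^2u_j^2\le\sigma(b)^2|u|^2$ to (\ref{e create}).  Any
other row contributes at most $(\sum_jc_{ij}b_{ij}u_j)^2$, for some
$|c_{ij}|\le1$ with $\sum_jc_{ij}^2\le r_i+1\le2r_i$.  Together these rows
contribute at most $R_{2p}(b)^2|u|^2\le2R_p(b)^2|u|^2$.  This proves
(\ref{e create}), and the same holds with rows and columns interchanged.

Now $H=H_++H_+^*$, where $H_+$ is obtained from $H$ by replacing each
$\eps_{ij}$ with $A_{ij}$.  We have shown that $H_+$ has norm at most
$\kappa$ on vectors of degree at most $p$.  Since $H_+^*$ lowers the
degree, the same is true of $H_+^*$ by duality.  Hence
$\E|H^pe_v|^2\le(2\kappa)^{2p}$ for every line $v$, and we sum over the
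non-zero lines.
\end{proof}

Next we remove the dimension.  The use of shells whose sizes grow doubly
exponentially is taken from \cite{lvhy}.

\begin{lemma}
\label{l count}
Suppose that $Y_k(b)\le1$.  Then there is a non-random set $J$ of fewer
than $16k$ lines such that $\sigma(b^J)\le1$ and
$\E\,\nu(X^J,\lambda_0)\le2k$, where $\lambda_0=3076$.
\end{lemma}

\begin{proof}
Put $p_l=4^{l+1}$ and $m_l=2^{p_l}$ for $l\ge0$, so that $m_0=16$ and
$m_{l+1}=m_l^4$.  Choose sets $I_l$ of fewer than $m_lk$ lines with
$\sigma(b^{I_l})+R_{p_l}(b^{I_l})\le1$, letting $I_l$ consist of all the
lines when $l$ is large.  Let $J=I_0$, let $H$ be the dilation of $X^J$,
and put $h_{vw}=\E H_{vw}^2$.  Define $V_0=J$ and
\[
   V_{l+1}=V_l\cup I_{l+1}\cup
   \Bigl\{w\colon\sum_{v\in V_l}h_{vw}>m_l^{-2}\Bigr\}.
\]
The last set has at most $m_l^2|V_l|$ elements, so by induction
$|V_l|\le2m_lk$.  Say that a line has \emph{level} $l\ge1$ if it lies in
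$V_l\setminus V_{l-1}$.  Write
\[
   H=\sum_{l\ge1}B_l+T+T^* .
\]
Here $B_l$ consists of the entries $H_{vw}$ for which the two levels are
$l$ and $l$, or $l$ and $l+1$.  The matrix $T$ consists of those for which
the level of $w$ exceeds that of $v$ by at least $2$.

The matrix $B_l$ is supported on $V_{l+1}\setminus V_{l-1}$, which is
disjoint from $I_{l-1}$.  With $p=p_{l-1}$, this set has at most
$2^{16p+1}k$ elements.  So Lemma~\ref{l moment} gives
\[
   \E\,\nu(B_l,3\cdot2^9)\le2^{16p+1}k\cdot2^{-18p}=2k\,4^{-p},
\]
and the sum of these numbers over $l$ is at most $k$.

The entries of $T$ are independent, and $\E TT^*\preceq1$.  If $w$ has
level $l+2$, then $\sum_v\E T_{vw}^2=\sum_{v\in V_l}h_{vw}\le m_l^{-2}$.
Hence
\[
   \E\norm{TT^*-\E TT^*}_\HS^2
   \le2\sum_w\Bigl(\sum_v\E T_{vw}^2\Bigr)^2
   \le2\sum_lm_l^{-2}|V_l|\le k,
\]
and therefore $\E\,\nu(T,2)\le k/9$.  Finally, the sum of the $B_l$ over
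odd $l$ is a direct sum, and so is the sum over even $l$.  Thus
\[
   \nu(X^J,\lambda_0)\le\nu(H,\lambda_0)
   \le\sum_l\nu(B_l,3\cdot2^9)+2\nu(T,2).
   \qedhere
\]
\end{proof}

For the lower bound we need a variant of Sinkhorn's scaling
\cite{sinkhorn}.

\begin{lemma}
\label{l scale}
If $\sigma_m(b)>1$, then there are diagonal contractions $D_1$ and $D_2$
such that every line of $D_1bD_2$ has norm at most $1$, and at least $m$
lines have norm exactly $1$.
\end{lemma}

\begin{proof}
Attach a number $\alpha_v\in(0,1]$ to each line $v$ so as to minimize
$\sum_{i,j}\alpha_ib_{ij}^2\alpha_j-\sum_v\log\alpha_v$, where $i$ runs
over rows and $j$ over columns.  Let
$z_{ij}=\sqrt{\alpha_i\alpha_j}\,b_{ij}$ and $I=\{v\colon\alpha_v<1\}$.
Differentiating in $\alpha_v$ shows that line $v$ of $z$ has norm at most
$1$, with equality if $v\in I$.  Since $b^I=z^I$, we have
$\sigma(b^I)\le1$, and so $|I|\ge m$.
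\end{proof}

\begin{lemma}
\label{l sigma}
With probability at least $1-e^{-k}$ we have
$s_k(X)\ge\frac14\sigma_{100k}(b)$.
\end{lemma}

\begin{proof}
We may assume that $\sigma_{100k}(b)=4/3$.  By Lemma~\ref{l scale}, and
transposing if necessary, $D_1XD_2$ has $r=50k$ rows of norm $1$.  Let $Z$
be the matrix formed by these rows.  Its columns have norm at most $1$, and
$s_k(X)\ge s_k(Z)$.  We have $\tr ZZ^*=r$ and $\E\tr(ZZ^*)^2\le2r$.  By
H\"older's inequality, the trace norm satisfies
$\E\norm Z_{S_1}\ge r/\sqrt2$.

Changing one row changes $\norm Z_{S_1}$ by at most $2$.  So by the
bounded differences inequality, $\norm Z_{S_1}\ge r/2$ with probability at
least $1-e^{-r/50}$.  On the other hand
$\norm Z_{S_1}\le\sqrt{kr}+r\,s_k(Z)$.  On this event, therefore,
$s_k(Z)\ge1/2-1/\sqrt{50}>1/3$.
\end{proof}

We also require two known facts about random signs.  The first is from
\cite{ms rad}, and the second is a case of \cite[Theorem~6.10]{blm}.

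\begin{thm}
\label{t rad}
There is a universal $c>0$ such that for all $x\ne0$ and $t>0$,
$\Pr\bigl(\sum x_i\eps_i>c^{-1}K(x,t)\bigr)\ge c^{-1}e^{-ct^2}$.
\end{thm}

\begin{thm}
\label{t conc}
Let $f=\sup_x\sum x_i\eps_i$, where $x$ ranges over a set of vectors with
$\norm x_2\le L$.  Then $\Pr(f>\E f+t)\le e^{-t^2/8L^2}$ for $t>0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t main}]
We begin with the lower bound for $s_k(X)$.  Let $C\ge100$ be a constant to
be chosen, and suppose that $y=Y_{Ck}(b)>0$.  By Lemma~\ref{l sigma} we may
assume that $\sigma(b^J)\le y/10$ for some set $J$ of fewer than $100k$
lines.  Let $p$ attain the maximum in the definition of $y$.  Then
$R_p(b^I)\ge0.9y$ whenever $I\supset J$ and $|I|<2^pCk$.  In particular
$p\ge1$.

For such a set $I$ there are unit vectors $u$ and $v$, vanishing on $I$,
with $K((b_{ij}u_iv_j),\sqrt p)\ge0.9y$.  Replace by zero the coordinates
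of $u$ with $u_i^2\le1/p$.  This changes the array $(b_{ij}u_iv_j)$ by at
most $\sigma(b^J)/\sqrt p$ in $\ell_2$, and so lowers $K$ by at most
$y/10$.  Do the same for $v$.  The two vectors are now supported on at
most $2p$ lines in all.  Starting from $I=J$, add these lines to $I$ and
repeat.  In this way we find at least $2^pCk/4p$ pairs $(u^a,v^a)$ of
vectors of norm at most $1$, with disjoint supports, such that
\[
   K\bigl((b_{ij}u^a_iv^a_j),\sqrt p\bigr)\ge y/2 .
\]

The variables $\xi_a=\langle u^a,Xv^a\rangle$ are independent.  Apply
Theorem~\ref{t rad} with $t=\theta\sqrt p$, where $\theta\le1$ is a small
constant, and use $K(x,\theta t)\ge\theta K(x,t)$.  This gives a universal
$\kappa>0$ such that $\Pr(|\xi_a|\ge\kappa y)\ge\kappa2^{-p/2}$.  Call $a$
\emph{good} if $|\xi_a|\ge\kappa y$.  The expected number of good indices
is at least $\kappa Ck/5$, which is at least $32k$ if $C$ is large enough.
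By Chernoff's inequality, the number $r$ of good indices is at least $16k$,
except with probability $e^{-4k}$.

Now multiply the entries of $X$ in each block
$\operatorname{supp}u^a\times\operatorname{supp}v^a$ by a new independent
sign $\tau_a$.  This changes neither the distribution of $X$ nor the set of
good indices.  Condition on the original matrix.  Let $X_\tau$ be the new
one, and let $Q_\tau$ be the $r\times r$ matrix with entries
$\langle u^a,X_\tau v^{a'}\rangle$, where $a$ and $a'$ are good.  Then
$s_k(Q_\tau)\le s_k(X_\tau)$, and $Q_\tau-Q_{\tau'}$ is diagonal, with
entries $(\tau_a-\tau'_a)\xi_a$.  If $s_k(Q_\tau)$ and $s_k(Q_{\tau'})$ are
both less than $\kappa y$, then $s_{2k}(Q_\tau-Q_{\tau'})<2\kappa y$, and so
$\tau$ and $\tau'$ differ at fewer than $2k$ good indices.  Thus the event
$s_k(Q_\tau)<\kappa y$ lies in a Hamming ball of radius $2k$ in
$\{-1,1\}^r$.  When $r\ge16k$, Hoeffding's inequality shows that such a
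ball has measure at most $e^{-4k}$.  Altogether
\[
   \Pr(s_k(X)<\kappa y)\le2e^{-4k}\le e^{-k}.
\]

We turn to the upper bound for $d_{Ck}(X)$.  It is trivial if $Y_k(b)=0$,
so assume that $Y_k(b)=1$.  Take $J$ from Lemma~\ref{l count}, and let $H$
be the dilation of $X^J$.  Lemma~\ref{l delete}, with $\sigma=1$ and
$\lambda=\lambda_0$, gives $\E\Gamma_k(H)\le(2\lambda_0+1)k$.  For $\rho$ as
in the definition of $\Gamma_k$, we have
$\tr H\rho=2\sum b^J_{ij}\rho_{ij}\eps_{ij}$, and
\[
   \sum_{i,j}(b^J_{ij}\rho_{ij})^2
   \le\sum_{i,j}(b^J_{ij})^2\rho_{ii}\le k .
\]
So by Theorem~\ref{t conc}, $\Gamma_k(H)\le(2\lambda_0+7)k$ with
probability at least $1-e^{-k}$.

By semidefinite duality there are a number $\mu\ge0$ and a diagonal
$D\succeq0$ such that $H\preceq\mu+D$ and $k\mu+\tr D=\Gamma_k(H)$.  Fewer
than $k$ lines $v$ have $D_{vv}>\Gamma_k(H)/k$.  After these are deleted,
the norm of $X^J$ is at most $2\Gamma_k(H)/k$.  Hence
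$d_{17k}(X)\le4\lambda_0+14$ with the required probability.
\end{proof}

\section{Application to Unitarily Invariant Norms}

In this section we prove Theorem~\ref{t norm}.  The first few indices are
dealt with by the following observation.

\begin{lemma}
\label{l first}
For every matrix $A$ and every $m\ge1$ we have
$\norm A\le d_m(A)+m\,\sigma(A)$ and
$Y_1(A)\le c_m(Y_m(A)+\sigma(A))$, where $c_m$ depends only on $m$.
\end{lemma}

\begin{proof}
The first inequality is clear.  For the second, choose $q$ with $2^q\ge m$,
and consider a value of $p$ in the definition of $Y_1$.  If $p\le q$, take
$I=\emptyset$ and use $R_p\le\sqrt q\,\sigma$.  If $p>q$, take the set that
belongs to $p-q$ in the definition of $Y_m$, and use
$R_p\le\sqrt{q+1}\,R_{p-q}$.
\end{proof}

\begin{lemma}
\label{l median}
Let $X$ have independent entries, and let $V=\max|X_{ij}|$.  Then
\[
   \Pr(Y_{12k}(X)>2y_k)\le4\cdot2^{-10k},\qquad
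   \Pr(\sigma(X)>2y_1+10V)\le4\cdot2^{-10}.
\]
\end{lemma}

\begin{proof}
We use Talagrand's control by two points \cite[Theorem~3.1.1]{talagrand}.
It states that if $\Pr(X\in\mathcal A)\ge1/2$, then, except with
probability $4\cdot2^{-r}$, there are $A,A'\in\mathcal A$ such that
$X_{ij}\in\{A_{ij},A'_{ij}\}$ at all but fewer than $r$ positions.  Take
$\mathcal A=\{Y_k\le y_k\}$ and $r=10k$.  The exceptional positions are
covered by fewer than $r$ lines, and $\sigma\le Y_1$.  Both assertions now
follow from monotonicity and subadditivity.
\end{proof}

As in \cite{ms}, we pass from quantiles to norms by means of
\cite[Theorems~6.1 and~7.1]{hms}, in the following form.

\begin{thm}
\label{t hms}
Let $Z_1,\dots,Z_n$ be independent random vectors in a Banach space, and put
$U=\max_l\norm{\sum_{i\le l}Z_i}$ and $V=\max_i\norm{Z_i}$.  If
$\Pr(U>t)<1/4e$, then $\E U\le C(t+\E V)$.  If $M$ is as in
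Theorem~\ref{t norm}, then $\norm U_M\approx\E U+\norm V_M$, with constants
as in that theorem.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t norm}]
Regard $X$ as the sum of its entries, taken in some order, in the space
$S_N$, and define $U$ and $V$ accordingly.  Then
$V=\max|X_{ij}|\le\norm X_{S_N}\le U$.  By Theorem~\ref{t hms} it is enough
to show that
\[
   \norm{(y_k)}_N\le C_1\E\norm X_{S_N},\qquad
   \E U\le C_1\bigl(\norm{(y_k)}_N+\E V\bigr).
\]
Multiplying the entries by independent signs leaves $V$ and the $y_k$
unchanged, and changes $\E U$ and $\E\norm X_{S_N}$ by a factor of at most
$2$.  So we may assume that the entries are symmetrically distributed.  We
will use the fact that any non-negative, non-increasing sequence satisfies
\begin{equation}
\label{e dilate}
   \norm{(x_k)}_N\le m\,x_1+m\norm{(x_{mk})}_N .
\end{equation}

Theorem~\ref{t main} gives $y_{Ck}\le2\E Y_{Ck}(X)\le4C\,\E s_k(X)$.
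Together with Lemma~\ref{l first} and $\sigma(X)\le\norm X$, it also gives
$y_1\le C_2\E\norm X$.  The first inequality now follows from
(\ref{e dilate}) and $\norm{(\E s_k(X))}_N\le\E\norm X_{S_N}$.

For the second, combine Lemma~\ref{l median}, Markov's inequality for $V$,
and Theorem~\ref{t main} at the indices $12k$.  With probability at least
$0.98$ we have $\sigma(X)\le2y_1+1000\,\E V$, and
$d_{12Ck}(X)\le2Cy_k$ for all $k$.  On this event, Lemma~\ref{l first} and
(\ref{e dilate}) show that $\norm X_{S_N}\le t$, where
$t=C_3(\norm{(y_k)}_N+\E V)$.  By L\'evy's inequality
$\Pr(U>t)\le0.04<1/4e$, and Theorem~\ref{t hms} completes the proof.
\end{proof}

\section{Application to Gaussian Matrices}

Let $X=(a_{ij}\gamma_{ij})$, where $a$ is a fixed matrix and the
$\gamma_{ij}$ are independent standard Gaussian variables.  Put
\[
   a_k^*=\min_{|I|<k}\max_{i,j}|a^I_{ij}|,\qquad
   \Lambda_k=\sigma_k(a)+\max_{j\ge1}a^*_{jk}\sqrt{1+\log j}.
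\]
By K\"onig's theorem, if $a_k^*>0$ then $a$ has $k$ entries of modulus at
least $a_k^*$, no two of which share a line.  For a diagonal matrix,
$(a_k^*)$ is the usual non-increasing rearrangement.

\begin{thm}
\label{t gauss}
There is a universal constant $C$ such that for each $k\ge1$, with
probability at least $1-Ce^{-k}$,
\[
   \Lambda_{Ck}\le C\min\{s_k(X),\sigma_k(X)\}
   \quad\text{and}\quad
   d_{Ck}(X)\le C\Lambda_k .
\]
Moreover $\E\norm X_{S_N}\approx\norm{(\Lambda_k)}_N$ for every symmetric
sequence space $N$.
\end{thm}

Since $\sigma_k\le d_k$, this says that the $k$th singular value is
comparable, up to a change of index, to the longest line that must survive
the deletion of $k$ lines.  The case $k=1$ corresponds to the estimate
$\E\norm X\approx\E\sigma(X)$ of \cite{lvhy}.

\begin{proof}
We first bound $\sigma_k(X)$ from below.  Suppose that $\sigma_{36k}(a)>1$.
By Lemma~\ref{l scale}, transposing if necessary, there is a matrix $z$ with
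$|z_{ij}|\le|a_{ij}|$ and $\sigma(z)\le1$, which has $r=18k$ rows of norm
$1$ and is zero elsewhere.  Then $\sum z_{ij}^2\min\{\gamma_{ij}^2,1\}$ is a
sum of $r$ independent variables with values in $[0,1]$ and means at least
$1/2$.  By Hoeffding's inequality it is at least $r/3$, except with
probability $e^{-k}$.  Deleting fewer than $k$ lines lowers it by at most
$k$, and so $\sigma_k(X)\ge1/2$ on this event.

Next fix $j$, and take $C_1jk$ entries of $a$ of modulus at least
$a^*_{C_1jk}$, no two in a line.  The probability that
$|\gamma_{11}|\ge\frac12\sqrt{1+\log j}$ is at least a constant multiple of
$1/j$.  So if $C_1$ is large, then except with probability $e^{-k}$, at
least $k$ of the corresponding Gaussian variables are that large.  In that
case $\sigma_k(X)\ge\frac12a^*_{C_1jk}\sqrt{1+\log j}$.  Choosing the best
$j$ gives the lower bound for $\sigma_k(X)$.  The lower bound for $s_k(X)$
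follows from Theorem~\ref{t main}, because $Y_k\ge\sigma_k$.

For the upper bound, suppose that $\Lambda_k=1/3$.  (If $\Lambda_k=0$ there
is nothing to prove.)  Then for each $p$ there is a set $I$ of fewer than
$2^p\cdot2k$ lines with $\sigma(a^I)+\sqrt p\max|a_{ij}^I|\le1$.  By
\cite[Proposition~2.1 and Lemma~2.2]{bvh}, the conclusion of
Lemma~\ref{l moment} holds for Gaussian entries and $p\ge2$, with
$\sqrt p\max|a_{ij}|$ in place of $R_p(b)$, and another constant in place
of $3$.  Apart from that lemma, the proof of Lemma~\ref{l count} used only
the estimate for $\E\norm{TT^*-\E TT^*}_\HS^2$, which is valid for Gaussian
entries as written.  Thus $\E\,\nu(X^J,C_2)\le4k$ for a set $J$ of fewer
than $32k$ lines, and so $\Pr(s_{72k}(X)\le C_2)\ge0.9$.  By
Theorem~\ref{t main},
\begin{equation}
\label{e gauss median}
   y_{C_3k}\le C_3\Lambda_k .
\end{equation}
Lemma~\ref{l median} and Theorem~\ref{t main} now give the bound for
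$d_{Ck}(X)$.

It remains to compute the norms.  We have shown that
$\Lambda_{C_4k}\le C_4\E s_k(X)$.  From the definition,
$\Lambda_1\le C_5(\Lambda_{C_4}+\sigma(a))$, and
$\sigma(a)\le2\E\norm X$.  So the lower bound follows from
(\ref{e dilate}).  For the upper bound, by Theorem~\ref{t norm},
(\ref{e gauss median}), and Lemmas~\ref{l first} and~\ref{l median}, we
need only check that $\E\sigma(X)\le C_6$ when $\Lambda_1=1$.  For
$0<\alpha\le1$, the entries of $a$ of modulus greater than $\alpha$ are
covered by at most $e^{1/\alpha^2}$ lines, each containing at most
$1/\alpha^2$ of them.  Hence at most $e^{2/\alpha^2}$ lines contain such an
entry.  List the lines in decreasing order of their largest modulus
$\alpha_r$.  Then $\alpha_1\le1$ and $\alpha_r^2\le2/\log r$.  Gaussian
concentration gives
\[
   \Pr(\sigma(X)>1+t)\le e^{-t^2/2}+\sum_{r\ge2}r^{-t^2/4},
\]
which suffices.
\end{proof}

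For Ky Fan norms we obtain the matrix version of a formula from \cite{glsw}
and \cite{ms}.

\begin{cor}
For every $m\ge1$,
\[
   \E\sum_{k=1}^ms_k(X)\approx\sum_{k=1}^m\sigma_k(a)
   +m\max_{j\ge1}a^*_{jm}\sqrt{1+\log j}.
\]
\end{cor}

\begin{proof}
Let $\beta$ denote the maximum on the right.  The right side is clearly at
most $\sum_{k\le m}\Lambda_k$.  Conversely, let $k\le m$.  Separating the
cases $jk\ge m$ and $jk<m$, we find that
\[
   \max_ja^*_{jk}\sqrt{1+\log j}\le\beta\sqrt{1+\log(2m/k)}
   +\sum_{l\ge0\colon2^lk<m}a^*_{2^lk}\sqrt{l+2}.
\]
Sum over $k\le m$.  The first term gives at most $Cm\beta$.  For the second,
use $\sum_{k<m/2^l}a^*_{2^lk}\le2^{-l}\sum_{k\le m}a_k^*$ and
$a_k^*\le\sigma_k(a)$.
\end{proof}

We close with two remarks on general symmetrically distributed entries.
First, $Y_k$ is monotone in the moduli.  So although $s_k$ is not a convex
function, it obeys a contraction principle: if $c_{ij}$ are fixed numbers
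with $|c_{ij}|\le1$, then Theorem~\ref{t main} shows that with probability
at least $1-2e^{-k}$,
\[
   s_{Ck}\bigl((c_{ij}X_{ij})\bigr)\le C\,s_k(X).
\]

Second, no constant depends on the size of the matrix.  For an infinite
matrix, define $s_k$, $d_k$ and $Y_k$ as the increasing limits of their
values on finite corners.  Then Theorem~\ref{t main} and
Lemma~\ref{l first} pass to the limit.  By the Borel--Cantelli lemma, almost
surely both inequalities of the theorem hold for all large $k$.  Now
membership of a bounded operator in a two-sided ideal of $B(\ell_2)$ depends
only on its singular values, and is unaffected by multiplying their size or
their index by a constant.  It follows that almost surely, for every such
ideal $\mathcal J$, the matrix $X$ defines an operator in $\mathcal J$ if
and only if the diagonal matrix with entries $Y_k(X)$ does.

\end{document}
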